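\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[total={17cm,22cm},top=2.5cm,left=2.3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Lipschitz structures which are approximately smooth at every point}
\author{Claude}
\date{Autonomous unpublished manuscript}

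\begin{abstract}
Given a topological manifold of dimension $n\neq 4$, we study how close to being smooth its bi-Lipschitz atlases can be. We construct a bi-Lipschitz atlas in which each transition map coincides, around every point, with a $C^\infty$ diffeomorphism outside a set whose density at that point vanishes to infinite order. Such a structure is unique up to isomorphism. As a consequence, the transition maps in Sullivan's theorem can be chosen so that the theorems of Rademacher and Lebesgue hold for them with no exceptional point. Both existence and uniqueness fail in dimension $4$, and uniqueness also fails if the Lebesgue point property is required to be uniform. The proof makes no use of hyperbolic manifolds.
\end{abstract}

\maketitle

\section{Introduction and main results}

In what follows $n\geq 2$, manifolds are second countable and have no boundary, and \emph{smooth} means $C^\infty$. We write $B(x,r)$ for the open ball in $\R^n$, $|E|$ for the Lebesgue measure of $E$, and $\Sp^n=\R^n\cup\{\infty\}$. A property holds \emph{near} a set if it holds on a neighbourhood of that set. A measurable set $E\subset\R^n$ will be called \emph{thin at $x$} if
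$$
|E\cap B(x,r)|=O(r^N)\quad\text{as } r\to0^+,\quad\text{for every } N\geq 1.
$$

Sullivan \cite{Su} proved that every topological manifold of dimension $n\neq4$ has an atlas with locally bi-Lipschitz transition maps, and that any two such atlases are isomorphic; see \cite{TV1} for a detailed account. These transition maps are differentiable almost everywhere, and almost every point is a Lebesgue point of their derivatives. We are concerned with the exceptional sets in these two statements.

\begin{problem}\label{problem}
Let $M$ be a topological manifold. Is there a locally bi-Lipschitz atlas on $M$ such that each transition map $f$ is differentiable at every point $x$ of its domain and satisfies there
\begin{equation}\label{lebesgue}
\lim_{r\to0^+}\frac1{|B(x,r)|}\int_{B(x,r)}|Df(y)-Df(x)|\,dy=0\ ?
\end{equation}
Or does the existence of such an atlas force $M$ to be smoothable?
\end{problem}

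This is an instance of the general question of which analytic conditions make a Lipschitz manifold smoothable, studied by Sullivan \cite{Su2} and by Heinonen and Keith \cite{HK}. Continuity of the derivatives is such a condition, and so it cannot be achieved on Kervaire's manifold \cite{Ke}. In \cite{HK}, Sobolev regularity of class $W^{1,2}$ of the frames of a cotangent structure is shown to be another one. In the same spirit, Shikata \cite{Sh} proved that closed Riemannian manifolds are diffeomorphic as soon as they are bi-Lipschitz equivalent with a constant close enough to $1$.

On the other hand, the classical constructions do not answer Problem \ref{problem}. Sullivan's method lifts a homeomorphism of a closed hyperbolic manifold to the unit ball and extends it by the identity. The result is bi-Lipschitz, but it repeats the same nonlinear pattern at every scale along the unit sphere, and is in general not differentiable there. Kirby's method \cite{Ki,EK} compresses a periodic homeomorphism of $\R^n$ into a ball, and the compression does not preserve Lipschitz bounds. We have found no answer to Problem \ref{problem} in the literature.

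We show that the atlas exists whenever $n\neq 4$, and that its transition maps can be taken in the following much smaller class.

\begin{definition}\label{definition}
A homeomorphism $f:U\to V$ between open subsets of $\R^n$ is approximately smooth if:
\begin{itemize}
\item[$(i)$] $f$ is locally bi-Lipschitz.
\item[$(ii)$] For every $x\in U$ there is a smooth diffeomorphism $\varphi_x$, defined near $x$, such that the set $\{f\neq\varphi_x\}$ is thin at $x$.
\item[$(iii)$] $f$ is smooth outside a relatively closed set of Hausdorff dimension at most $n-2$.
\end{itemize}
\end{definition}

These conditions are local. They are stable under composition and inversion, because bi-Lipschitz maps preserve thinness and Hausdorff dimension. We may therefore speak of approximately smooth atlases, of approximately smooth manifolds, and of approximately smooth embeddings between such manifolds of the same dimension. Our main results are the following.

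\begin{theorem}\label{existence}
Every topological manifold of dimension $n\neq4$ has an approximately smooth atlas. The transition maps of this atlas are locally bi-Lipschitz, have Taylor expansions of all orders at every point, and satisfy \eqref{lebesgue} at every point.
\end{theorem}

\begin{theorem}\label{approximation}
Let $f:M\to N$ be a homeomorphism between approximately smooth manifolds of dimension $n\neq4$, and let $d$ be a metric defining the topology of $N$. For every continuous $\varepsilon:M\to(0,+\infty)$ there is an approximately smooth homeomorphism $g:M\to N$ with $d(f,g)<\varepsilon$ on $M$.
\end{theorem}

Thus the structure given by Theorem \ref{existence} is unique up to an isomorphism arbitrarily close to the identity. Theorem \ref{approximation} applies in particular to open subsets of $\R^n$ and to smooth manifolds. We will deduce both theorems from classical smoothing theory on a ball and from the next result, which holds in dimension $4$ as well.

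\begin{theorem}\label{deformation}
Let $W\subset\R^n$ be open and let $C\subset W$ be compact. There exist a compact set $L\subset W$ and a number $\rho>0$ with the following property. Let $P\subset W$ be a finite set with $\dist(\cdot,P)<\rho$ on $L$, and let $Z\subset W$ be a neighbourhood of $P$. Then there is a neighbourhood $Z'$ of $P$ such that, for every $\varepsilon>0$, the following holds for some $\delta>0$.

If $h:W\to\R^n$ is an approximately smooth embedding with $|h-\id|<\delta$ on $W$ and $h=\id$ on $Z$, then there is an approximately smooth homeomorphism $H$ of $\R^n$ such that
$$
H=h\ \text{ on } C,\qquad H=\id\ \text{ on } Z'\cup(\R^n\setminus L),\qquad |H-\id|<\varepsilon\ \text{ on }\R^n.
$$
\end{theorem}

Theorem \ref{deformation} is a counterpart of the deformation theorems of \v{C}ernavski\u{\i} \cite{Ce}, Edwards and Kirby \cite{EK}, and Sullivan \cite{Su}. From Kirby \cite{Ki} we take the idea of pulling $h$ back by an immersion and filling the holes with a Schoenflies theorem. Kirby immerses a punctured torus. Sullivan immerses a punctured hyperbolic manifold, whose existence rests on the theorem of Deligne and Sullivan \cite{DeS}. We immerse a neighbourhood of the $(n-1)$-skeleton of a Whitney decomposition, in such a way that only finitely many maps occur after rescaling. Finiteness of this kind was used by Carleson \cite{Ca} and by Tukia and V\"ais\"al\"a \cite{TV2} in the quasiconformal extension problem, and here it gives the Lipschitz bounds. The pointwise regularity comes from two further freedoms: the cubes may shrink as fast as we wish, and the immersion may send most of them into the set where $h$ is the identity. In particular, we recover Sullivan's theorem without \cite{DeS}.

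The paper is organized as follows. In Section \ref{sectionball} we prove a Schoenflies theorem for approximately smooth maps. Section \ref{sectiondeformation} contains the construction of the immersion and the proof of Theorem \ref{deformation}. Theorems \ref{approximation} and \ref{existence} are proved in Section \ref{sectionapproximation}. In Section \ref{sectionlimit} we explain why the restriction $n\neq4$ is needed and why \eqref{lebesgue} cannot be made uniform.

\section{Extension from the boundary of a ball}\label{sectionball}

The goal of this section is the following extension theorem.

\begin{theorem}\label{schoenflies}
Let $D\subset\Sp^n$ be a smoothly embedded closed $n$-ball, and let $g$ be an approximately smooth embedding of a neighbourhood of $\partial D$ into $\Sp^n$. Then there is an approximately smooth embedding $G$ of a neighbourhood of $D$ into $\Sp^n$ such that $G=g$ near $\partial D$.
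\end{theorem}

The proof is Mazur's infinite repetition argument \cite{Ma}, in an explicit form close to that of Gehring \cite{Ge}. To obtain condition $(ii)$ we arrange the copies along a thin cusp. We will use the disc theorem \cite[Chapter 8, Theorem 3.1]{Hi2}: two equally oriented smooth embeddings of the closed $n$-ball into a connected oriented smooth $n$-manifold differ by a compactly supported diffeomorphism.

\begin{proof}
\textbf{1.} We begin with a normalization. Let $K_+=\Sp^n\setminus\operatorname{int}D$. Let $K_-\subset\operatorname{int}D$ be a concentric ball, so large that the closure of the open shell $S=\Sp^n\setminus(K_+\cup K_-)$ lies in the domain of $g$. By the Jordan--Brouwer theorem, $\Sp^n\setminus g(S)$ is the union of two disjoint compact sets $K'_+$ and $K'_-$, with frontiers $g(\partial K_+)$ and $g(\partial K_-)$.

By $(iii)$, $g$ is a diffeomorphism near some point of $S$. We compose on both sides with diffeomorphisms of $\Sp^n$, using the disc theorem and a dilation. We may then assume that this point is $\infty$, that $g=\id$ near $\Sp^n\setminus B(0,1)$, and that $K_\pm$ and $K'_\pm$ lie in $B(0,1)$.

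\medskip

\textbf{2.} Fix a large integer $j_0$ and set, for $j\geq0$,
$$
t_j=\frac1{\log(j+j_0)},\qquad r_j=\frac{t_j-t_{j+1}}{10},\qquad \sigma_j(x)=t_je_1+r_jx.
$$
All the ratios $r_{j+1}/r_j$ are as close to $1$ as we wish, and $r_j\leq \min\{e^{-1/t_j},t_j/16\}$. Let
$$
Y=\bigcup_{j\geq 0}\sigma_j(B(0,8)).
$$
If $\sigma_j(B(0,8))$ meets $B(0,s)$, then $t_j\leq2s$, and the sum of the corresponding $r_j$ is at most $s$. Hence $|Y\cap B(0,s)|\leq c_n\,s\,e^{-(n-1)/(2s)}$, and $Y$ is thin at $0$.

Consider the sets
$$
X=\Sp^n\setminus\bigcup_j\sigma_j(K_+\cup K_-),\qquad X'=\Sp^n\setminus\bigcup_j\sigma_j(K'_+\cup K'_-).
$$
Let $\Gamma:X\to X'$ be the homeomorphism equal to $\sigma_jg\sigma_j^{-1}$ on $X\cap\sigma_j(B(0,1))$ for each $j$, and to the identity elsewhere.

\medskip

\textbf{3.} We next construct a map which shifts the copies of $K_+$ and fixes those of $K_-$. Let $N_\pm$ be the open $2$-neighbourhood of the segment $[0,\pm5e_1]$. The disc theorem in $N_\pm\setminus K_-$ gives a diffeomorphism $\psi_\pm$, compactly supported in $N_\pm$, which is the identity near $K_-$ and the translation by $\pm5e_1$ near $K_+$. For each choice of sign the sets $\sigma_j(N_\pm)$ are pairwise disjoint. Let $\Psi_\pm$ be equal to $\sigma_j\psi_\pm\sigma_j^{-1}$ on these sets and to the identity elsewhere.

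In the coordinates given by $\sigma_j$, the similarity $\sigma_j(x-5e_1)\mapsto\sigma_{j+1}(x+5e_1)$ is close to the identity. Using a fixed cut-off function, we obtain a diffeomorphism supported in $\sigma_j(B(-5e_1,2))$ which agrees with this similarity on $\sigma_j(B(-5e_1,1))$ and whose derivative is within $1/2$ of the identity. These diffeomorphisms have disjoint supports. Let $\Theta$ be their product and let
$$
\tau=\Psi_+^{-1}\circ\Theta\circ\Psi_-,\qquad E=\sigma_0(K_++5e_1).
$$
Then $\tau$ is bi-Lipschitz, is smooth away from $0$, and is the identity outside $Y$. Moreover,
\begin{equation}\label{shift}
\begin{aligned}
&\tau=\sigma_{j+1}\sigma_j^{-1}\ \text{ near }\sigma_j(K_+),\qquad \tau=\id\ \text{ near }\sigma_j(K_-),\\
&\tau(\sigma_0(x+5e_1))=\sigma_0(x)\ \text{ for $x$ near }K_+.
\end{aligned}
\end{equation}
In particular $\tau(X\setminus E)=X$.

\medskip

\textbf{4.} Since $\Gamma=\id$ near $E$, the map $T=\Gamma\tau\Gamma^{-1}$ is a homeomorphism from $X'\setminus E$ onto $X'$. By \eqref{shift}, it equals $\sigma_{j+1}\sigma_j^{-1}$ at the points of $X'$ close to $\sigma_j(K'_+)$, and it equals the identity at those close to $\sigma_j(K'_-)$. Extending it by these formulas, we get a homeomorphism
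$$
T:\Sp^n\setminus E\to\Sp^n\setminus\sigma_0(K'_+),
$$
which is approximately smooth away from $0$. On a punctured neighbourhood of $0$, the local Lipschitz constants of $T$ and $T^{-1}$ are bounded in terms of the bi-Lipschitz constants of $\tau$ and of $g|_{\overline S}$. Hence $T$ is bi-Lipschitz near $0$. Also $T=\id$ outside $Y$, so $(ii)$ holds at $0$ with $\varphi_0=\id$. Thus $T$ is approximately smooth.

Finally, let $G(x)=\sigma_0^{-1}T\sigma_0(x+5e_1)$. This is an approximately smooth homeomorphism from $\operatorname{int}D$ onto $\Sp^n\setminus K'_+$. By the last identity in \eqref{shift}, it coincides with $g$ close to $\partial D$, and we extend it across $\partial D$ by $g$.
\end{proof}

\section{Cutting off embeddings close to the identity: Proof of Theorem \ref{deformation}}\label{sectiondeformation}

Let $\Omega\subset\R^n$ be bounded and open, and let $w:\Omega\to(0,+\infty)$ be $1$-Lipschitz with $w\leq\dist(\cdot,\partial\Omega)$. Such a function can be found below any prescribed positive continuous function on $\Omega$. We denote by $\cQ$ the family of maximal closed dyadic cubes $Q\subset\Omega$ with $10\diam Q\leq\min_Qw$. These cubes cover $\Omega$ and have disjoint interiors. Their concentric doubles $2Q$ lie in $\Omega$ and satisfy
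$$
9\diam Q\leq w\leq23\diam Q\quad\text{on }2Q.
$$
Hence the doubles form a locally finite family in $\Omega$, and if $2Q\cap2Q'\neq\emptyset$, then the side lengths $\ell(Q)$ and $\ell(Q')$ differ by a factor of at most $2$. Let $Q_0=[0,1]^n$, and let $\sigma_Q$ be the map of the form $x\mapsto b+\ell(Q)x$ which sends $Q_0$ onto $Q$. Only finitely many configurations
\begin{equation}\label{configurations}
\{\sigma_Q^{-1}(Q')\ :\ Q'\in\cQ,\ 2Q'\cap2Q\neq\emptyset\}
\end{equation}
occur as $Q$ ranges over $\cQ$.

The main step towards Theorem \ref{deformation} is the following lemma.

\begin{lemma}\label{immersion}
Let $a:\Omega\to\R^n$ be a bounded continuous map which is the identity near a compact set $C\subset\Omega$, and let $\eta>0$. If $w$ is small enough, and $K$ denotes the union of the cubes of $\cQ$ meeting $C$, then there is a smooth map $\alpha:\Omega\to\R^n$ such that:
\begin{itemize}
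\item[$(1)$] $|\alpha-a|<\eta$ on $\Omega$, and $\alpha=\id$ near $K$.
\item[$(2)$] $D\alpha$ is invertible on $\partial Q$ for every $Q\in\cQ$.
\item[$(3)$] The set of maps $\{\alpha\circ\sigma_Q|_{2Q_0}:Q\in\cQ\}$ is finite.
\end{itemize}
\end{lemma}

A \emph{formal immersion} on an open subset of $\R^n$ is a pair $(\beta,\Phi)$ of smooth maps with values in $\R^n$ and $GL_n(\R)$ respectively. It is \emph{holonomic} where $\Phi=D\beta$. We need the Smale--Hirsch--Gromov theorem in its relative and $C^0$-dense form near a polyhedron of positive codimension; see \cite{Hi1} and \cite[Theorem 7.2.1]{EM}.

\begin{fact}\label{hprinciple}
Let $X\subset\R^n$ be a compact polyhedron of dimension less than $n$, let $X_0$ be a subpolyhedron, and let $\eta>0$. Let $(\beta_0,\Phi_0)$ be a formal immersion near $X$ which is holonomic near $X_0$. Then, on some neighbourhood of $X$, there is a smooth homotopy $(\beta_t,\Phi_t)$, $t\in[0,1]$, of formal immersions, constant near $X_0$, such that $|\beta_t-\beta_0|<\eta$ and $(\beta_1,\Phi_1)$ is holonomic.
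\end{fact}

\begin{proof}[Proof of Lemma \ref{immersion}]
We take $w$ so small that $a$ oscillates by less than $\eta/4$ on each $2Q$, and that $a=\id$ on $2Q$ whenever $2Q\cap K\neq\emptyset$. The \emph{model} of a formal immersion $(\beta,\Phi)$ at $Q$ will be the restriction of $(\beta\circ\sigma_Q,\ \ell(Q)\,\Phi\circ\sigma_Q)$ to $2Q_0$. This rescaling preserves holonomy.

\medskip

\textbf{1.} We first construct a formal immersion with finitely many models. Fix a smooth function $\theta\geq0$, positive on $Q_0$ and supported in the interior of $2Q_0$, and put
$$
\theta_Q=\frac{\theta\circ\sigma_Q^{-1}}{\sum_{Q'\in\cQ}\theta\circ\sigma_{Q'}^{-1}}.
$$
For the finitely many cubes with $2Q\cap K\neq\emptyset$, let $a_Q=\id$ and $c_Q=1$. For the other cubes, let $c_Q=1/\ell(Q)$, and let $a_Q$ be a constant within $\eta/4$ of the value of $a$ at the centre of $Q$. Since $a$ is bounded, these constants can be taken from a finite set. Define
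$$
\alpha_0=\sum_Q\theta_Qa_Q,\qquad \Phi_0=\Big(\sum_Q\theta_Qc_Q\Big)I.
$$
Then $|\alpha_0-a|<\eta/2$, and $(\alpha_0,\Phi_0)=(\id,I)$ near $K$. Apart from finitely many cubes, the model at $Q$ is determined by the configuration \eqref{configurations} and the constants attached to its cubes. So there are finitely many models.

\medskip

\textbf{2.} Each double meets a bounded number of other doubles. We can therefore colour $\cQ$ with finitely many colours $1,\dots,m$, in such a way that distinct cubes of the same colour have disjoint doubles. Let $A_k$ be the union of $K$ and the boundaries of the cubes of colour at most $k$. We construct by induction formal immersions $(\alpha_k,\Phi_k)$ on $\Omega$ which have finitely many models, are holonomic near $A_k$, equal $(\id,I)$ near $K$, and satisfy $|\alpha_k-\alpha_{k-1}|<\eta/(2m)$.

Suppose that $(\alpha_{k-1},\Phi_{k-1})$ is given and that $Q$ has colour $k$. Consider the model at $Q$ together with the set $A=\sigma_Q^{-1}(A_{k-1}\cap2Q)$. Apply Fact \ref{hprinciple} to this model, with $X=\partial Q_0$, $X_0=X\cap A$ and tolerance $\eta/(2m)$. Denote the homotopy by $(\beta_t,\Xi_t)$; it is constant on an open neighbourhood $N_0$ of $X_0$. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ near $X$. We choose its support so close to $X$ that it lies in the domain of the homotopy and in the interior of $2Q_0$, and meets $A$ only inside $N_0$. On this support, replace the model by
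$$
x\mapsto\big(\beta_{\chi(x)}(x),\ \Xi_{\chi(x)}(x)\big).
$$
The new pair is holonomic near $\partial Q_0$, and it has not changed near $A$ or near $\partial(2Q_0)$.

Only finitely many pairs consisting of a model and a set $A$ occur. We make the above choices once for each of them and transport the results to the disjoint sets $2Q$. This defines $(\alpha_k,\Phi_k)$. Its model at an arbitrary cube is determined by the previous model at that cube, and by the relative positions and the new models of the cubes of colour $k$ in \eqref{configurations}. Hence it again has finitely many models, and the induction is complete. The map $\alpha=\alpha_m$ satisfies $(1)$, $(2)$ and $(3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deformation}]
We may suppose that $C\neq\emptyset$. Let $\Omega$ be a finite union of open balls with $C\subset\Omega$ and $L:=\overline\Omega\subset W$. Choose $\rho>0$ so that the $3\rho$-neighbourhood of $L$ lies in $W$. Given $P$ and $Z$, choose $r\in(0,\rho)$ so that the balls $B(p,3r)$, $p\in P$, are pairwise disjoint and contained in $Z$. Set $Z'=\bigcup_{p\in P}B(p,r)$, and let $\varepsilon>0$.

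\medskip

\textbf{1.} We first choose the immersion. Let $\Sigma$ be the union of the hyperplanes bisecting the pairs of points of $P$, together with one arbitrary hyperplane. For $x\notin\Sigma$, let $p(x)$ be the point of $P$ nearest to $x$. Write $d(x)=\dist(x,\partial\Omega)$ and $d_0=\frac12\min_Cd$. Take a continuous function $\lambda:\Omega\to[0,1]$ which vanishes near $C\cup(\Sigma\cap\Omega)$ and satisfies
\begin{equation}\label{lambda}
\lambda(x)=1\quad\text{whenever}\quad\dist(x,C)\geq d_0\ \text{ and }\ \dist(x,\Sigma)\geq e^{-1/d(x)}.
\end{equation}
The formula
$$
a(x)=x+\lambda(x)(p(x)-x),
$$
with $a=\id$ on $\Sigma\cap\Omega$, defines a continuous map on $\Omega$. It is the identity near $C$, satisfies $|a-\id|<\rho$, and sends $B(p,2r)\cap\Omega$ into $B(p,2r)$ for every $p\in P$.

Let $\cQ$, $K$ and $\alpha$ be given by Lemma \ref{immersion}, with $\eta=r$ and with $w\leq\min\{\varepsilon,r,d,e^{-1/d}\}$. Then $\alpha(\Omega)\subset W$, and
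\begin{equation}\label{trivialcubes}
\alpha(2Q)\subset Z\quad\text{if}\quad Q\cap Z'\neq\emptyset\quad\text{or}\quad\lambda\equiv1\text{ on }2Q.
\end{equation}
Indeed, in the first case $2Q$ lies in some $B(p,2r)$. In the second case $2Q$ misses $\Sigma$, so $a$ is constant on $2Q$ with value in $P$.

By $(2)$ and $(3)$ of Lemma \ref{immersion} and compactness, there are $s\in(0,1/10)$ and $\delta>0$ with the following property. For every $Q\in\cQ$ and every $x$ in the shell
$$
S_Q=\{x:\dist(x,\partial Q)<s\ell(Q)\},
$$
the map $\alpha$ is a smooth embedding on $B(x,s\ell(Q))$, and
\begin{equation}\label{ontoball}
\alpha\big(B(x,s\ell(Q)/10)\big)\supset B(\alpha(x),\delta).
\end{equation}
We decrease $\delta$ so that $\alpha=\id$ on the $2\delta$-neighbourhood of $K$, and so that $\delta<s\ell(Q)/10$ for the finitely many cubes $Q\subset K$. None of these choices involves $h$.

\medskip

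\textbf{2.} Now let $h$ be as in the statement. For $x\in S_Q$, let $\widehat h(x)$ be the unique point such that
\begin{equation}\label{pullback}
\alpha(\widehat h(x))=h(\alpha(x)),\qquad|\widehat h(x)-x|<s\ell(Q)/10.
\end{equation}
It exists by \eqref{ontoball}. If $x\in S_Q\cap S_{Q'}$, then the two candidates lie in $B(x,s\ell(Q))$, where $\alpha$ is injective, so they coincide. Locally $\widehat h$ is the composition of $\alpha$, $h$ and a smooth local inverse of $\alpha$. It is also injective on each $S_Q$: if $\widehat h(x)=\widehat h(x')$, then $\alpha(x)=\alpha(x')$ and $|x-x'|<s\ell(Q)$, whence $x=x'$. Thus $\widehat h|_{S_Q}$ is an approximately smooth embedding. The rescaled map $\sigma_Q^{-1}\circ\widehat h|_{S_Q}\circ\sigma_Q$ depends only on $h$ and on $\alpha\circ\sigma_Q|_{2Q_0}$. Hence only finitely many rescaled maps occur.

\medskip

\textbf{3.} We define $H$ on each cube $Q$, so that $H=\widehat h$ near $\partial Q$ and $H(Q)\subset2Q$.

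If $Q\subset K$, then $\widehat h=h$ near $\partial Q$, and we set $H=h$ on $Q$. If $\alpha(2Q)\subset Z$, then $\widehat h=\id$ on $S_Q$, and we set $H=\id$ on $Q$. When both cases occur we have $Q\subset Z$, and the two definitions agree.

For any other cube, take a smooth convex body $D\subset\operatorname{int}Q$ such that $Q\setminus\operatorname{int}D$ lies within $s\ell(Q)/10$ of $\partial Q$. Apply Theorem \ref{schoenflies} to $\widehat h$ near $\partial D$. The extension $G$ maps $\operatorname{int}D$ onto the component of $\Sp^n\setminus\widehat h(\partial D)$ which contains the connected set $\widehat h(S_Q\cap\operatorname{int}D)$. This is the bounded component. To see it, pick $x\in S_Q\cap D$ with $\dist(x,\partial D)>s\ell(Q)/2$. By \eqref{pullback}, the point $\widehat h(x)$ lies in $\operatorname{int}D$ and is missed by the linear homotopy from the inclusion of $\partial D$ to $\widehat h|_{\partial D}$. So $\widehat h|_{\partial D}$ has degree $1$ around this point. It follows that $G(D)$ lies in the convex hull of $\widehat h(\partial D)$, and hence in $2Q$. We set $H=G$ on $D$ and $H=\widehat h$ on $Q\setminus D$. We use the same $D$ and $G$, up to rescaling, for cubes having the same rescaled map in step 2.

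\medskip

\textbf{4.} The map $H:\Omega\to\Omega$ coincides with $\widehat h$ near the union of the boundaries of the cubes. It is therefore locally an approximately smooth homeomorphism. Since $H(Q)\subset2Q$, the linear homotopy from the identity to $H$ is a proper homotopy in $\Omega$. So $H$ restricts on each component of $\Omega$ to a covering of degree $1$ of that component, and $H$ is a homeomorphism of $\Omega$. Moreover $|H-\id|<w\leq\min\{\varepsilon,d\}$. Setting $H=\id$ outside $\Omega$, we obtain a homeomorphism of $\R^n$ with $|H-\id|<\varepsilon$. It equals $h$ on $C$, and it is the identity on $Z'$ by \eqref{trivialcubes}.

The maps $\sigma_Q^{-1}\circ H\circ\sigma_Q|_{Q_0}$ form a finite set. Hence there is $\Lambda\geq1$ such that $H$ and $H^{-1}$ are locally $\Lambda$-Lipschitz on $\Omega$. They are then $\Lambda$-Lipschitz on $\R^n$, as one sees by cutting a segment at its first and last points outside $\Omega$.

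\medskip

\textbf{5.} It remains to examine a point $x\in\partial\Omega$. Let $t>0$ be small, and let $Q$ be a cube meeting $B(x,t)$ on which $H$ is not the identity. Then $\diam Q\leq\frac1{10}\min\{t,e^{-1/t}\}$ and $2Q\subset B(x,2t)$. By \eqref{trivialcubes} and \eqref{lambda}, some point of $2Q$ is within $e^{-1/(2t)}$ of $\Sigma$. Therefore
$$
\{H\neq\id\}\cap B(x,t)\subset\{y\in B(x,t):\dist(y,\Sigma)\leq2e^{-1/(2t)}\}.
$$
As $\Sigma$ is a finite union of hyperplanes, the set $\{H\neq\id\}$ is thin at $x$. This is $(ii)$, with $\varphi_x=\id$. The same inclusion shows that $H=\id$ near $x$ if $x\notin\Sigma$. The set $\partial\Omega\cap\Sigma$ is contained in finitely many intersections of a sphere with a hyperplane, so its dimension is at most $n-2$. This gives $(iii)$ and completes the proof.
\end{proof}

\begin{remark}
If $h$ is merely locally bi-Lipschitz, one can omit $P$, take $a=\id$, and fill the cubes with the Lipschitz Schoenflies theorem (see \cite{GV}). Steps 1 to 4 then produce a bi-Lipschitz homeomorphism $H$, close to the identity and supported in $W$, which agrees with $h$ on $C$. This extension property is due to Sullivan \cite{Su}.
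\end{remark}

\section{Approximation of homeomorphisms and construction of the atlas}\label{sectionapproximation}

Following Sullivan's scheme \cite{Su,TV1}, we approximate a homeomorphism by diffeomorphisms on small balls and glue the approximations together. The hypothesis $n\neq4$ is used only through the next statement.

\begin{fact}\label{smoothing}
Let $n\neq4$, let $B\subset\R^n$ be an open ball, and let $D\subset B$ be a finite, possibly empty, union of disjoint closed balls. Let $f:B\to\R^n$ be a topological embedding which is a smooth embedding near $D$. For every continuous $\varepsilon:B\to(0,+\infty)$ there is a diffeomorphism $g:B\to f(B)$ with $g=f$ on $D$ and $|g-f|<\varepsilon$.
\end{fact}

For $n\leq3$ this is classical; see \cite{Mo,Mu}. For $n\geq5$ it is a special case of the results of Kirby and Siebenmann \cite{KS}. Indeed, $B/D$ has the homotopy type of a graph, and $\mathrm{TOP}/\mathrm{DIFF}$ is simply connected \cite[Essay V, \S5]{KS}. So the smooth structure pulled back by $f$ is concordant to the standard one relative to $D$ \cite[Essay IV, Theorem 10.1]{KS}. Concordant structures are related by an arbitrarily small isotopy relative to $D$ \cite[Essay I, Theorem 4.1]{KS}.

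We also recall a standard fact of dimension theory. Every open cover of an $n$-manifold has a locally finite open refinement whose members can be coloured with $n+1$ colours, so that distinct members of the same colour are disjoint.

\begin{proof}[Proof of Theorem \ref{approximation}]
\textbf{1.} We start by fixing the places where the gluing will be done. Put $m=n+1$. Cover $M$ by a locally finite family of relatively compact coordinate balls, each of which is mapped by $f$ into a chart of $N$. Refining this cover as above and shrinking, we obtain a locally finite family $(B_i)$ of such balls, a colouring of the indices by $1,\dots,m$, and compact sets
$$
B_i\supset K_i^0\supset K_i^1\supset\dots\supset K_i^m,\qquad K_i^{k}\subset\operatorname{int}K_i^{k-1}.
$$
The sets $K_i^m$ cover $M$, and the sets $K_i^0$ of any one colour are pairwise disjoint. For $0\leq k\leq m$ let
$$
A_k=\bigcup_{\operatorname{colour}(i)\leq k}K_i^k,\qquad A_k'=\bigcup_{\operatorname{colour}(i)<k}K_i^k.
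$$
These sets are closed. We have $A_0=\emptyset$, $A_m=M$, and $A_k'\subset\operatorname{int}A_{k-1}$ for $k\geq1$. For each $i$ of colour $k$, choose a compact set $C_i$ and an open set $W_i$ with
$$
A_k'\cap K_i^k\subset\operatorname{int}C_i,\qquad C_i\subset W_i,\qquad\overline{W_i}\subset\operatorname{int}A_{k-1}\cap\operatorname{int}K_i^0.
$$
Let $L_i$ and $\rho_i$ be given by Theorem \ref{deformation} for $(W_i,C_i)$, in the coordinates of $B_i$. Cover $L_i$ by finitely many nonempty open subsets of $W_i$ of diameter less than $\rho_i$. Collecting these for all $i$, we get a locally finite family $(O_\nu)$.

\medskip

\textbf{2.} We now make $f$ smooth near a discrete set. Remove from $M$ the sets $\partial B_i$. For each pair $i,j$, remove also the singular set of the transition map on $B_i\cap B_j$, and the preimage in $B_i\cap B_j$ of the singular set of the transition map between the corresponding charts of $N$. By $(iii)$ and local finiteness, what remains is open and dense. Inside it, choose small coordinate balls $b_\nu$ with pairwise disjoint closures and $\overline{b_\nu}\subset O_\nu$.

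Apply Fact \ref{smoothing} on each $b_\nu$, with $D=\emptyset$ and an error tending to $0$ at $\partial b_\nu$. This changes $f$ by as little as we wish, and does not change the sets $f(b_\nu)$ or $f(B_i)$. Let $P$ be the closed discrete set of the centres of the $b_\nu$. We may thus assume that, for every $i$, the map $f$ is a smooth embedding near the finite set $P\cap B_i$, in the charts attached to $B_i$. By construction, $\dist(\cdot,P\cap W_i)<\rho_i$ on $L_i$.

Fact \ref{smoothing} now gives, for each $i$, approximately smooth homeomorphisms
\begin{equation}\label{local}
g_i:B_i\to f(B_i)
\end{equation}
which approximate $f$ within any prescribed positive continuous error. They coincide with $f$ on a neighbourhood of $P\cap B_i$ which does not depend on the error.

\begin{claim}\label{claim}
For each $k=0,\dots,m$ there is a neighbourhood $Z_k$ of $P$ with the following property. For every continuous $\varepsilon:M\to(0,+\infty)$ there is a continuous injection $g:A_k\to N$, approximately smooth on $\operatorname{int}A_k$, such that $d(g,f)<\varepsilon$ on $A_k$ and $g=f$ on $A_k\cap Z_k$.
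\end{claim}

\textbf{3.} The claim is trivial for $k=0$. Assume it for $k-1$, and let $i$ range over the indices of colour $k$. Let $Z\subset Z_{k-1}$ be a neighbourhood of $P$ such that the maps \eqref{local} equal $f$ on $Z\cap B_i$. Theorem \ref{deformation}, applied to $P\cap W_i$ and $Z\cap W_i$, provides neighbourhoods $Z_i'$. By local finiteness,
$$
Z_k=Z\cap\bigcap_i\big(Z_i'\cup(M\setminus L_i)\big)
$$
is a neighbourhood of $P$.

Let $\varepsilon$ be given. The sets $K_i^0$ form a locally finite family of disjoint compact sets, and the closed sets
$$
F=A_k'\setminus\bigcup_i\operatorname{int}C_i\qquad\text{and}\qquad F'=\bigcup_iK_i^k
$$
are disjoint. Since $f$ is a homeomorphism, we can decrease $\varepsilon$ so that any maps which are $\varepsilon$-close to $f$ send $F$ and $F'$ to disjoint sets, and send distinct sets $K_i^0$ to disjoint sets.

Choose $\varepsilon_i>0$ so that $d(f\circ H,f)<\varepsilon/2$ for every homeomorphism $H$ supported in $L_i$ with $|H-\id|<\varepsilon_i$. Let $\delta_i$ be the corresponding number in Theorem \ref{deformation}. Take $g:A_{k-1}\to N$ from the induction hypothesis and $g_i$ from \eqref{local}. If they are close enough to $f$, then each map
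$$
h_i=g_i^{-1}\circ g
$$
is defined on $W_i$ and is $\delta_i$-close to the identity. This can be arranged for all $i$ at once, by local finiteness. The map $h_i$ is an approximately smooth embedding and is the identity on $Z\cap W_i$. Let $H_i$ be given by Theorem \ref{deformation}. It preserves $K_i^0$, and $g_i\circ H_i=g$ on $C_i$. If $g_i$ was taken close enough to $f$, we also have $d(g_i\circ H_i,f)<\varepsilon$ on $K_i^0$. Define $g^*:A_k\to N$ by
$$
g^*=g\ \text{ on }A_k',\qquad g^*=g_i\circ H_i\ \text{ on }K_i^k.
$$
The two formulas agree near $A_k'\cap K_i^k$. Hence $g^*$ is continuous, and near each point of $\operatorname{int}A_k$ it is an approximately smooth embedding. It is $\varepsilon$-close to $f$, and it equals $f$ on $A_k\cap Z_k$.

The map $g^*$ is injective on $A_k'$. It is injective on $A_k\cap\bigcup_i(K_i^k\cup C_i)$ as well, because there it is given by the embeddings $g_i\circ H_i|_{K_i^0}$, which have disjoint images. Finally $g^*(F)\cap g^*(F')=\emptyset$. Any two points of $A_k$ are covered by one of these three statements, so $g^*$ is injective. Claim \ref{claim} follows.

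\medskip

\textbf{4.} For $k=m$ we obtain an approximately smooth embedding $g:M\to N$ with $d(g,f)<\varepsilon$. If $\varepsilon$ is small enough, then $g$ is proper and sends each component of $M$ into the same component of $N$ as $f$ does. The image of that component is open and closed, and so $g$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
By the covering fact recalled above, the manifold is the union of open sets $U_1,\dots,U_{n+1}$, each homeomorphic to an open subset of $\R^n$. Suppose that $M_k=U_1\cup\dots\cup U_k$ has an approximately smooth atlas, as is the case for $k=1$. Let $\phi:U_{k+1}\to\R^n$ be a chart and let $U=U_{k+1}\cap M_k$. Theorem \ref{approximation} gives an approximately smooth homeomorphism $\psi:U\to\phi(U)$ with
$$
|\psi(x)-\phi(x)|<\min\big\{1,\tfrac12\dist(\phi(x),\R^n\setminus\phi(U))\big\},\qquad x\in U.
$$
Extended by the identity, $\psi\circ\phi^{-1}$ is a continuous bijection of $\R^n$, hence a homeomorphism. Its composition with $\phi$ is a chart on $U_{k+1}$ which equals $\psi$ on $U$. Adding this chart, we obtain an approximately smooth atlas on $M_{k+1}$. The existence of the atlas follows by induction.

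Now let $f$ be a transition map and let $x$ be a point of its domain. Fix $N\geq1$. If $y\neq x$ is close enough to $x$, thinness implies that the ball $B(y,|y-x|^N)$ contains a point where $f=\varphi_x$. Since $f-\varphi_x$ is Lipschitz near $x$, we get
$$
f(y)-\varphi_x(y)=O(|y-x|^N).
$$
So $f$ has the same Taylor expansions at $x$ as $\varphi_x$, and in particular $Df(x)=D\varphi_x(x)$. Moreover, $Df$ is bounded near $x$ and equals $D\varphi_x$ almost everywhere on $\{f=\varphi_x\}$. Hence the average in \eqref{lebesgue} is $O(r)$.
\end{proof}

\section{The limiting cases}\label{sectionlimit}

Donaldson and Sullivan \cite{DoS} showed that some topological $4$-manifolds have no quasiconformal atlas, and that some homeomorphic smooth $4$-manifolds are not quasiconformally equivalent. Bi-Lipschitz maps are quasiconformal, so Theorems \ref{existence} and \ref{approximation} both fail for $n=4$. Thus the atlas in Problem \ref{problem} exists for all $n$-manifolds if and only if $n\neq4$.

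We finish by showing that \eqref{lebesgue} cannot be required to hold uniformly in Theorem \ref{approximation}. The reason is a standard mollification argument, which we include for completeness.

\begin{proposition}\label{uniform}
Let $f:M\to N$ be a bi-Lipschitz homeomorphism between closed connected smooth manifolds. Assume that, in local coordinates, the mean oscillation of $Df$ on $B(x,r)$ tends to $0$ with $r$, locally uniformly in $x$. Then $M$ and $N$ are diffeomorphic.
\end{proposition}

\begin{proof}
Embed $N$ in a Euclidean space and let $\pi$ be the nearest point projection onto $N$. Take a smooth partition of unity $(\theta_i)$ subordinate to a finite atlas of $M$. Let $f_{i,r}$ be the mollification of $f$ at scale $r$ in the $i$-th chart, and let $f_r=\sum_i\theta_if_{i,r}$. We have $f_{i,r}=f+O(r)$ on the support of $\theta_i$.

By the hypothesis and Chebyshev's inequality, for each $x$ there is a point $y$ at distance $O(r)$ from $x$, at which $f$ is differentiable, such that $Df_{i,r}(x)=Df(y)+o(1)$ for all $i$ with $x$ in the support of $\theta_i$. Here the derivatives are read in one chart, and the error is uniform in $x$. Since $\sum_iD\theta_i=0$ and $Df(y)$ takes values in $T_{f(y)}N$, it follows that
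$$
D(\pi\circ f_r)(x)=Df(y)+o(1).
$$
The maps $Df(y)$ are uniformly injective. So, for small $r$, the map $\pi\circ f_r$ is a local diffeomorphism, hence a covering. It is homotopic to $f$, and therefore it is a diffeomorphism.
\end{proof}

\begin{example}
Let $M$ be one of Milnor's exotic $7$-spheres \cite{Mi}. By Theorem \ref{approximation}, every homeomorphism $M\to\Sp^7$ is a uniform limit of bi-Lipschitz homeomorphisms which are differentiable and satisfy \eqref{lebesgue} at every point. By Proposition \ref{uniform}, the limit in \eqref{lebesgue} is locally uniform for none of them.
\end{example}

\end{document}
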